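\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mP}{\mathbb P}
\newcommand{\mE}{\mathbb E}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\numberwithin{equation}{section}

\begin{document}
\title{A Characterisation of Condition $(T)$\\
for Diffusions in a Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For diffusions in a uniformly elliptic random environment with finite range of
dependence, Schmitz derived condition $(T)$ from an inequality on the local
drift, and proposed $(T)$ as the characterisation of ballistic behavior when
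$d\ge2$. We replace the drift inequality by a hypothesis that is also necessary.
When $d=2$ or $d\ge4$, condition $(T)$ holds if and only if there is a
deterministic non-zero limiting velocity. When $d=2$ it even follows from
transience in a single direction, so that directionally transient planar
diffusions are ballistic. In every dimension $d\ge2$, including $d=3$, it is
equivalent to the ballistic law of large numbers together with the invariance
principle.
\end{abstract}

\section{Introduction}

Sznitman's condition $(T)$ asks that a motion in a random environment be
exponentially unlikely to leave a wide slab on the wrong side. It was introduced
for random walks in \cite{Sz01}. Schmitz \cite{S1} carried it over to diffusions,
using the renewal structure of Shen \cite{Shen}, and showed that it implies
ballistic behavior when $d\ge2$. In \cite{S2} he checked it for several classes
of coefficients, in support of the belief that it holds for every ballistic
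diffusion. Here we derive $(T)$ from the long-time behavior of the diffusion,
with no special assumption on the coefficients.

The setting is that of \cite{S2}. A jointly measurable group $(t_x)_{x\in\R^d}$
of measure preserving maps acts on a probability space $(\Omega,\mathcal A,\mP)$.
The symmetric matrix $a(x,\om)=a(t_x\om)$ and the vector $b(x,\om)=b(t_x\om)$
satisfy, for some $\nu\ge1$ and all $\om$,
\begin{equation}\label{coef}
\nu^{-1}Id\le a\le\nu\,Id,\qquad |b|\le\nu,\qquad
a(\cdot,\om),\ b(\cdot,\om)\text{ are $\nu$-Lipschitz}.
\end{equation}
Let $\cH_F$ be the $\sigma$-field generated by the coefficients in $F\subset\R^d$.
We assume that for some $R>0$,
\begin{equation}\label{range}
\cH_F\text{ and }\cH_{F'}\text{ are independent whenever }d(F,F')>R.
\end{equation}
The quenched law $P_{x,\om}$ is the law of the diffusion $X$ with generator
$\mathcal L_\om=\frac12\sum a_{ij}\partial^2_{ij}+\sum b_i\partial_i$ started at
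$x$. The annealed law is $P_x=\mP\times P_{x,\om}$.

\begin{defn}
Condition $(T)|\ell$ holds for $\ell\in S^{d-1}$ if, for all unit vectors $\ell'$
near $\ell$ and all $\gamma>0$,
\begin{equation}\label{T}
\limsup_{L\to\infty}L^{-1}\log
P_0[X\cdot\ell'\text{ hits $-\gamma L$ before }L]<0.
\end{equation}
Condition $(T')|\ell$ asks the same with $L^{-s}$ in place of $L^{-1}$, for every
$s\in(0,1)$.
\end{defn}

By \cite{S1}, when $d\ge2$ each of these conditions implies that
\begin{align}
&P_0\text{-a.s., }X_t/t\to v,\text{ with $v$ deterministic and }v\cdot\ell>0,
\label{lln}\\
&\begin{aligned}
&\text{under $P_0$, $s^{-1/2}(X_{s\cdot}-s\cdot v)$ converges in law on
$C(\R_+,\R^d)$}\\
&\text{to a non-degenerate Brownian motion as $s\to\infty$.}
\end{aligned}\label{clt}
\end{align}
The main result of \cite{S2}, Theorem 2.1 there, provides a constant $c_1>1$
such that $(T)|\ell$ follows from
\begin{equation}\label{drift}
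\mE[(b(0,\om)\cdot\ell)_+]>c_1\,\mE[(b(0,\om)\cdot\ell)_-].
\end{equation}
This is not a necessary condition: the divergence-free examples of \cite{S2}
satisfy $(T)$ however small their non-zero mean drift. We weaken \eqref{drift}
to conditions that are necessary.

\begin{thm}\label{main}
$(d\ge2)$ Assume \eqref{coef} and \eqref{range}. Each of the following implies
$(T)|\ell$.
\begin{itemize}
\item[(a)] $d=2$, and $P_0$-a.s.\ $X_t\cdot\ell\to\infty$.
\item[(b)] $d\ge4$, and \eqref{lln} holds.
\item[(c)] Both \eqref{lln} and \eqref{clt} hold.
\end{itemize}
\end{thm}

Together with \cite{S1} this gives:

\begin{cor}
$(d\ge2)$ Conditions $(T)|\ell$ and $(T')|\ell$ are both equivalent to the
conjunction of \eqref{lln} and \eqref{clt}. If $d\ne3$, they are equivalent to
\eqref{lln} alone, which therefore implies \eqref{clt}. If $d=2$, they are
equivalent to almost sure transience in direction $\ell$.
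\end{cor}

This settles the question of \cite{S1,S2} when $d\neq3$. When $d=3$ we fall short
of it, since we do not know whether \eqref{clt} can be dropped. We also leave
open whether transience suffices when $d\ge3$, and we do not determine the best
constant in \eqref{drift}.

For diffusions, the closest later work is Goergen's \cite{Go}. It gives an
effective criterion for $(T')$, and examples of $(T')$ in $d\ge4$ that violate
\eqref{drift}. By the corollary these examples satisfy $(T)$. More is known for
i.i.d.\ uniformly elliptic walks on $\Z^d$. There $(T)$ follows from polynomial
exit estimates, by Berger, Drewitz and Ram\'irez \cite{BDR} and Guerra and
Ram\'irez \cite{GR}; see also \cite{Gu}. All these criteria assume a quantitative
bound on exit probabilities, which Theorem \ref{main} does not.

A recent preprint of OpenAI \cite{OAI} proves, for the same lattice model and
all $d\ge2$, that directional transience implies ballisticity. Its main theorem
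concerns the velocity, and not $(T)$. Its central estimate is a lattice analogue
of \eqref{M} below, obtained from transience alone, which is more than we achieve
for diffusions when $d\ge3$. Like our Section \ref{s:gauss}, it compares two
walks at Gaussian scales and retains quenched mass in tubes, and Lemma
\ref{side} is a continuous version of a confinement argument found there. We use
none of its results.

In Section \ref{s:crit} we reduce \eqref{T} to a bound on the negative moments of
a quenched crossing probability. The reduction uses a ratio in the spirit of the
effective criteria of \cite{Sz02,Go}.

In Section \ref{s:high} we prove this bound for ballistic diffusions when
$d\ge4$. We launch many diffusions in one environment and use that they rarely
meet, as in Berger \cite{Be}. The resulting estimate resembles Janson's
inequality \cite{Ja}.

In Section \ref{s:gauss} we prove the bound in any dimension $d\ge2$, provided
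one transverse coordinate has Gaussian fluctuations. The diffusion can then be
steered into many disjoint tubes, all of which a trap would have to block. The
comparison of two copies goes back to \cite{BS}.

In Section \ref{s:plane} we show that in the plane transience forces Gaussian
fluctuations. As in Zerner and Merkl \cite{ZM}, planarity enters through curves
that must cross. The proof of Theorem \ref{main} is completed there.

\medskip\noindent{\bf Convention on constants:}
The letters $c,C$ denote positive constants that may change from one occurrence
to the next. They may depend on the law of the environment and on the choice of
coordinates. Further dependence is indicated.

\section{A criterion for Condition $(T)$}\label{s:crit}

Fix $\ell\in S^{d-1}$. An invertible linear map turns the model into one of the
same kind. We always use linear coordinates $x=(x_1,x_\perp)$ in which the
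\emph{height} $x_1$ is a positive multiple of $x\cdot\ell$, and $R<\frac14$.
The diffusion has \emph{asymptotic direction} $v$ if $P_0$-a.s.\ $|X_t|\to\infty$
and $X_t/|X_t|\to v/|v|$. If moreover $v\cdot\ell>0$, we can place $v$ on the
first axis, and we then call the coordinates \emph{adapted} to $\ell$.

\emph{Level} $n$ is the hyperplane $\{x_1=n\}$, and $T_n$ is its hitting time.
We write $X^i_t$ for the coordinates of $X_t$, $\cG_n=\cH_{\{x_1\le n\}}$, and
\[
q_n(x)=P_{x,\om}[T_{x_1+n}<T_{x_1-1}],\qquad
q(x)=P_{x,\om}[T_{x_1-1}=\infty],
\]
with $q_n=q_n(0)$ and $q=q(0)$. Note that $q_n\downarrow q$.

\begin{thm}\label{crit}
$(d\ge2)$ Assume that there is an asymptotic direction $v$ with $v\cdot\ell>0$,
and that in adapted coordinates
\begin{equation}\label{M}
\sup_{n\ge1}\ n^{-1}\,\mE[q_n^{-A}]<\infty\quad\text{for every }A>0.
\end{equation}
Then \eqref{T} holds with $\ell'=\ell$, for all $\gamma>0$.
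\end{thm}

\subsection{Two tools}

\emph{Shifting.} Let $D$ be an open set containing the $\frac18$-neighborhood of
a segment $[x,z]$. Let $u$ be a non-negative $\mathcal L_\om$-harmonic function
on $D$, or the quenched probability to enter $\{x_1\ge n\}$ before leaving $D$.
Then
\begin{equation}\label{shift}
u(x)\ge\kappa^{1+|x-z|}u(z),
\end{equation}
with $\kappa>0$ depending only on the constants in \eqref{coef} and on $d$. To
see this, chain Harnack's inequality \cite[Corollary 9.25]{GT} along the segment.
In the second case the support theorem \cite{Bass} takes over when the segment
comes close to the half-space. We refer to \eqref{shift} as shifting from $x$
to $z$.

\emph{Locality.} The quenched law of the diffusion stopped on leaving an open set
$D$ is $\cH_D$-measurable. A \emph{cube} is a set $z+[0,1]^d$ with $z\in\Z^d$,
and two cubes are \emph{adjacent} if they intersect. Run two diffusions
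independently in the same environment, up to finite stopping times. Decomposing
according to the sets of cubes they visit, and using \eqref{range}, we find that
\begin{equation}\label{fact}
\begin{aligned}
&\text{on the event that they visit no pair of adjacent cubes, their annealed}\\
&\text{law is that of two diffusions in independent environments.}
\end{aligned}
\end{equation}

\subsection{The proof of Theorem \ref{crit}}

\begin{lemma}\label{side}
For $L,W\ge1$, the $P_0$-probability that $|x_\perp|_\infty$ reaches $W$ before
the path leaves $\{|x_1|<L\}$ is at most $Ce^{-cW/L}$.
\end{lemma}

\begin{proof}
Choose $M$ so that with $P_0$-probability at least $\frac12$ the path stays in
$\mathcal C=\{|x_\perp|_\infty<x_1/2+M\}$ forever. Let $f(x)=x_1\pm x_i$ with
$i\ge2$. Suppose that $f$ first reaches a value $s\ge0$ at a point $x$ with
$|x_1|<L$. The quenched law of the path so far is $\cH_{\{f\le s\}}$-measurable.

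Shift from $x$ to $z=x+(2M+1)e_1$. The cone $z+\mathcal C$ lies in
$\{f>s+1\}$, so its coefficients are independent of the past. Its part below
level $L$ lies in $\{f<s+CL\}$. Hence, given the past, the path reaches level $L$
before $f$ reaches $s+CL$ with probability at least $c$. Iterate this, and note
that $\pm x_i\ge W$ and $|x_1|<L$ imply $f\ge W-L$.
\end{proof}

For integers $i,j$ with $i+2\le j$, and $y\in\R^{d-1}$, set
\[
\alpha_{i,j}(y)=P_{(j-1,y),\om}[T_i<T_j],\qquad
\beta_{i,j}(y)=P_{(i+1,y),\om}[T_j<T_i].
\]
By \eqref{shift}, both change by at most a constant factor when $y$ moves by a
bounded amount, and $\beta_{i,j}\ge e^{-C(j-i)}$.

Fix integers $I<J$ and a bounded open set $\Xi\subset\R^{d-1}$. Let $u(x)$ be the
quenched probability to hit level $I$ before hitting level $J$ or leaving
$\R\times\Xi$. Put
\[
m(h)=\sup_{y\in\Xi}u(h,y),\qquad \delta(h)=m(h)-m(h+1).
\]
Then $m(I)=1$, $m(J)=0$, and $m$ is non-increasing. If $I\le i<x_1<j\le J$, the
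strong Markov property gives $u(x)\le m(j)+(m(i)-m(j))P_{x,\om}[T_i<T_j]$. Taking
$x_1=j-1$ and $x_1=i+1$, we obtain
\begin{equation}\label{dec}
\delta(j-1)\le\big(m(i)-m(j)\big)\sup_\Xi\alpha_{i,j},\qquad
\delta(i)\ge\big(m(i)-m(j)\big)\inf_\Xi\beta_{i,j}.
\end{equation}
In particular $\delta(j-1)\le\rho_{i,j}\,\delta(i)$, where
$\rho_{i,j}=\sup_\Xi\alpha_{i,j}/\inf_\Xi\beta_{i,j}$. Let
$D(L)=P_0[T_{-L}<T_1]$.

\medskip\noindent\emph{Step 1: $D(L)$ decays faster than any power of $L$.}
Take $I=-L$, $J=1$ and $\Xi=(-L^3,L^3)^{d-1}$. By \eqref{M} and a union bound,
outside an event of probability smaller than any power of $L$ we have
$\inf_\Xi\beta_{i,1}\ge L^{-1/2}$ for all $-L\le i\le-1$. Then \eqref{dec} gives
$m(i+1)\le(1-L^{-1/2})m(i)$, so that $u(0)\le e^{-\sqrt L}$. By Lemma \ref{side},
exits from $\R\times\Xi$ contribute at most $Ce^{-cL^2}$.

\medskip\noindent\emph{Step 2: $D(L)$ decays exponentially.}
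Define
\[
\Phi(L)=\sup_{y,y'}\mE\big[(\alpha_{0,L}(y)/\beta_{0,L}(y'))^{1/2}\big].
\]
Then $D(L-1)\le\Phi(L)\le(D(L-1)\,\mE[q_L^{-1}])^{1/2}$. Thus $\Phi$ also decays
faster than any power.

Let $L'=2L+1$ and fix $y,y'$. Take $I=0$, $J=L'$, and let $\Xi$ be the union of
the two open boxes of side $2L^3$ centered at $y$ and $y'$. Since
$\rho_{L-1,L+2}\le C$, three applications of \eqref{dec} give
\[
\delta(L'-1)\le C\rho_{0,L}\,\rho_{L+1,L'}\,\delta(0).
\]
Let $\eta$ and $\eta'$ be the quenched probabilities, from $(L'-1,y)$ and from
$(1,y')$, to leave $\R\times\Xi$ before hitting level $0$ or $L'$. Then
$\alpha_{0,L'}(y)\le\delta(L'-1)+\eta$ and $\delta(0)\le\beta_{0,L'}(y')+\eta'$.
Therefore
\[
\alpha_{0,L'}(y)/\beta_{0,L'}(y')\le
C\rho_{0,L}\,\rho_{L+1,L'}+e^{CL}(\eta+\eta').
\]
The two factors $\rho$ are independent. By a union bound over pairs of unit cells
of $\Xi$, each satisfies $\mE[\rho^{1/2}]\le CL^{6d}\Phi(L)$. Lemma \ref{side}
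gives $\mE[\eta+\eta']\le Ce^{-cL^2}$. Hence, for large $L$,
\[
\Phi(2L+1)\le L^{C}\Phi(L)^2+e^{-cL^2}.
\]
It follows that $\Psi(L)=L^{C+2}(\Phi(L)+e^{-L})$ satisfies
$\Psi(2L+1)\le\Psi(L)^2$ for large $L$. Since $\Psi(L)\to0$, there is $L_0$ with
$\Phi(2^k(L_0+1)-1)\le\exp(-2^k)$ for all $k$. As $D$ is monotone,
$D(L)\le Ce^{-cL}$.

\medskip\noindent\emph{Step 3: slabs.}
Take $I=-\lfloor\gamma L\rfloor$, $J=\lceil L\rceil$ and $\Xi=(-L^3,L^3)^{d-1}$.
By \eqref{dec},
\[
u(0)\le\sum_{h=0}^{J-1}\delta(h)\le\sum_{h=0}^{J-1}\sup_\Xi\alpha_{I,h+1}.
\]
The right side has expectation at most $CL^{3d}D(|I|)$. Step 2 and Lemma
\ref{side} now give \eqref{T}. \qed

\section{Condition $(T)$ for ballistic diffusions when $d\ge4$}\label{s:high}

\begin{thm}\label{high}
$(d\ge4)$ Under \eqref{lln}, $\mE[q^{-A}]<\infty$ for every $A>0$. In particular
\eqref{M} holds.
\end{thm}

\subsection{A renewal structure}

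In this subsection $d\ge2$, and we assume only that $X^1_t\to\infty$ $P_0$-a.s.
We use a variant of the constructions of \cite{SZ,Shen} in which renewals occur
at integer levels. Set
\[
O=(-\tfrac14,1)\times(-1,1)^{d-1},\qquad
Q=(\tfrac12,\tfrac34)\times(-\tfrac12,\tfrac12)^{d-1}.
\]
Let $p_\om(x,\cdot)$ be the density at time $1$ of the diffusion started at $x$
and killed outside $x+O$. By Aronson's lower bound \cite{Ar}, after decreasing
$\kappa$ we have $p_\om(x,\cdot)\ge\kappa/|Q|$ on $x+Q$, for all $x$ and $\om$.

Let $n\ge0$ be an integer and $x=X_{T_n}$. Suppose that during the next unit of
time the path stays in $x+O$ and ends at $z\in x+Q$. We then \emph{mark} level $n$
with probability $\kappa/(|Q|p_\om(x,z))$, using extra randomness. If $n$ is
marked, we call this part of the path a \emph{kick}. Whatever $\om$ and the
earlier path, $n$ is marked with probability $\kappa$, and the kick then ends
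uniformly in $x+Q$.

A marked level $n$ is a \emph{cut}, with \emph{base} $X_{T_n}$, if after the kick
the path stays above height $n+\frac14$ forever. The \emph{past at level $n$}
consists of $\cG_n$, the path up to $T_n$, and the marks below $n$.

Let $p$ be the annealed probability that the diffusion started uniformly in $Q$
stays above height $\frac14$ forever. Let $P^+$ be the annealed law conditioned on
this event. Under $P^+$ we regard $0$ as a cut with base at the origin. A
\emph{piece} is the path from the end of the kick at one cut to the base of the
next cut, seen from the base of the former. Its \emph{height} $H\ge1$ is the
difference of the two levels.

\begin{lemma}\label{ren}
We have $p>0$ and $\mP[q>0]=1$. Moreover:
\begin{itemize}
\item[(i)] Given the past at level $n$, this level is a cut with probability
$\kappa p$. The path after the kick, seen from the base, then has law $P^+$. The
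path after the first cut also has law $P^+$.
\item[(ii)] Given the past at level $n$, the probability that $[n,n+h]$ contains
no cut is at most a deterministic $\eps(h)$, with $\eps(h)\to0$.
\item[(iii)] Under $P^+$ the pieces are i.i.d., and $E^+[H]<\infty$. The
transverse part $\chi$ of the starting point of a piece is uniform on
$(-\frac12,\frac12)^{d-1}$, and independent of the piece translated by
$-(0,\chi)$.
\item[(iv)] Under \eqref{lln}, the set of points within any fixed distance of a
piece has finite mean volume.
\end{itemize}
\end{lemma}

The proof is in the Appendix.

\subsection{Probes}

A \emph{probe} is a random experiment run in a given environment. It visits cubes
successively, at most $\Gamma$ new ones at a time. It either stops after finitely
many visits and \emph{fails}, or goes on forever and \emph{succeeds}. We require
that for every set $F$ of cubes, the quenched law of the probe, killed when it is
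about to visit a cube outside $F$, depends only on the coefficients in $F$.

Let $Z$ be the quenched probability of success. For a cube $z$, let $\phi(z)$ be
the annealed probability that the probe succeeds and visits a cube adjacent
to $z$.

\begin{lemma}\label{probe}
Assume $\mE[Z]\ge p_0>0$, $\sum_z\phi(z)^2\le\Delta$ and $\Gamma\max\phi\le\Delta$.
Then
\[
\mP[Z<p_0/8]\le2e^{-c(p_0)/\Delta}.
\]
\end{lemma}

\begin{proof}
Call $\sum_{z\in F}\phi(z)$ the weight of $F$. The weight of the visited set,
restricted to the event of success, has annealed expectation at most $\Delta$.
Modify the probe so that it also fails as soon as this weight exceeds
$2\Delta/p_0$. The new success probability $Z'\le Z$ has mean at least $p_0/2$,
and a failed probe visits a set of weight at most $3\Delta/p_0$.

Run $k=\lfloor p_0^2/(12\Delta)\rfloor$ modified probes independently in one
environment. For $j<k$, consider the event that the first $j$ fail and together
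visit exactly $F$. Its quenched probability is $\cH_F$-measurable, and vanishes
unless $F$ has weight at most $p_0/4$. For such $F$, the next probe succeeds
without visiting a cube adjacent to $F$ with annealed probability at least
$p_0/4$. The quenched probability of this is independent of $\cH_F$. By
induction, $\mE[(1-Z')^k]\le(1-p_0/4)^k$. Markov's inequality gives
$\mP[Z'<p_0/8]\le(1-p_0/8)^k$.
\end{proof}

The \emph{basic probe} from a point $x$ starts the diffusion uniformly in $x+Q$,
and fails if the height drops to $x_1+\frac14$. For a measure $\mu$ of mass at
most $1$ on an integer level, let $\phi_\mu$ be the $\mu$-average of the functions
$\phi$ of these probes.

\begin{lemma}\label{coll}
$(d\ge4)$ Assume \eqref{lln}. If $\mu$ has density at most $\theta\le1$, then
\[
\max\phi_\mu\le C\theta,\qquad
\sum_z\phi_\mu(z)^2\le C\theta^{(d-3)/(d-1)}.
\]
\end{lemma}

\begin{proof}
Translate a $P^+$-path by an independent point distributed according to $\mu$.
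Let $U(n,y)$ be the intensity of its bases on $\Z\times\R^{d-1}$. Condition on the
pieces translated as in Lemma \ref{ren}(iii). This fixes the level of the $i$-th
base. Its transverse position contains $i$ independent uniform summands, so it
has density at most $\min(\theta,Ci^{-(d-1)/2})$. A level carries at most one
base. Hence $U\le\theta$, $\int U(n,y)\,dy\le1$, and
\[
\|U\|_2^2\le\sum_n\sup_yU(n,y)\le\sum_{i\ge0}\min(\theta,Ci^{-(d-1)/2})
\le C\theta^{(d-3)/(d-1)}.
\]
Let $g(n,y)$ be the probability that a piece comes within distance $10d$ of
$(n,y)$. Then $\|g\|_1<\infty$ by Lemma \ref{ren}(iv). Each piece is independent
of its base, and kicks stay within $O$ of a base. So $\phi_\mu(z)\le U*g$ on the
bottom face of the cube $z$. Both claims follow from Young's inequality.
\end{proof}

\subsection{The proof of Theorem \ref{high}}

Let $u(x)=P_{x,\om}[T_{-1}=\infty]$, so that $q=u(0)$. Let $\mu_M$ be the uniform
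law on $\{0\}\times[-M,M]^{d-1}$, and run the basic probe from a $\mu_M$-point.
Shifting gives $q\ge e^{-CM}Z$. Lemmas \ref{probe} and \ref{coll} yield
\begin{equation}\label{tail}
\mP[q<e^{-CM}]\le2\exp(-cM^{d-3}),\qquad M\ge1.
\end{equation}
This proves the theorem when $d\ge5$.

Now let $d=4$. From \eqref{tail} we retain that $\mE[\log(1/q)]<\infty$. We will
improve the constant in \eqref{tail} by spreading the starting point further at a
comparable cost.

Let $B,B'\ge2$ be integers. Let $w(x)$ be the quenched probability to leave the
box $x+(-\frac12,B)\times(-B',B')^3$ through its top, starting from $x$. Let
$K(x,\cdot)$ be the law of the exit point given this event. We have
$w\ge c(B)$, and $\lim_{B'\to\infty}w(0)\ge\kappa^2q(e_1)$. So there is $C_1$,
independent of $B$, such that $\mE[\log(1/w(0))]\le C_1$ when $B'$ is large given
$B$. Put
\[
G=\tfrac12\,\mE\iint|z_2-z_2'|\,K(0,dz)K(0,dz').
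\]

We claim that $G$ can be made arbitrarily large. By Lemma \ref{coll}, fix $M_0$ so
that two basic probes from $\mu_{M_0}$, in independent environments, both succeed
and visit no adjacent cubes with probability at least $p^2/2$. Let $s>0$. By Lemma
\ref{ren}(iii), the second coordinate of a $P^+$-path at time $T_B$ contains a
number of independent uniform summands that tends to infinity with $B$. So for
large $B$, and then large $B'$, the following holds with probability at least
$p^2/4$: both paths leave the box at the origin through the top, they visit no
adjacent cubes until then, and their second coordinates at exit differ by more
than $s$. By \eqref{fact} the same bound holds in a common environment. Shifting
the starting points to the origin gives $G\ge c(M_0)s$, which proves the claim.

Fix $B,B'$, and define a new probe. Draw $x^0$ from $\mu_M$, and $J$ uniformly in
$\{1,\dots,M\}$. For $j=0,\dots,M-1$ proceed as follows. Visit all cubes that meet
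the box at $x^j$. If $j\ge J$, draw $z$ from $K(x^j,\cdot)$. If $j<J$, draw two
independent points and let $z$ be the one with the larger second coordinate. Set
$x^{j+1}=z+e_1$.

Successive boxes lie in layers at distance $\frac12$. Hence, under the annealed
law and given $J$, the pairs $(x^{j+1}-x^j,w(x^j))$ are independent, and
independent of $x^0$. The sum $S=(x^M-x^0)\cdot e_2$ has conditional mean
$JG+M\bar m$, where $\bar m=\mE\int z_2K(0,dz)$, and variance at most $MB'^2$. So
with probability at least $\frac12$,
\begin{equation}\label{pass}
\sum_{j<M}\log(1/w(x^j))\le4C_1M,\qquad |S-JG-M\bar m|\le2B'\sqrt M.
\end{equation}
The probe fails if \eqref{pass} does not hold. Otherwise it continues as the basic
probe from $x^M$. Thus $\mE[Z]\ge p/2$.

The better of two samples has law at most $2K$, and
$u(x)\ge\kappa^2w(x)\int u(z+e_1)K(x,dz)$. Therefore $q\ge e^{-C_2M}Z$, with $C_2$
independent of $B$ and $B'$.

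On \eqref{pass}, restricting $S$ to an interval of length $2M$ restricts $J$ to at
most $3M/G$ values, when $M$ is large. So the annealed law of $x^M$ on
\eqref{pass} has density at most $1/(GM^3)$. The first $M$ steps contribute to
$\phi$ a function bounded by $C(B,B')M^{-3}$, whose sum is at most $C(B,B')M$.
Also $\Gamma\le C(B,B')$. By Lemma \ref{coll}, we may apply Lemma \ref{probe} with
$\Delta=CG^{-1/3}M^{-1}$ for large $M$. We obtain
\[
\mP[q<c\,e^{-C_2M}]\le2\exp(-cG^{1/3}M),
\]
where $c$ does not depend on $G$. As $G$ is arbitrary, the theorem follows. \qed

\section{Condition $(T)$ under Gaussian fluctuations}\label{s:gauss}

We say that $(G)$ holds if there are a function $r$, regularly varying with index
$\frac12$, and random continuous functions $w^n$ on $[0,1]$, converging in law to
standard Brownian motion, such that
\[
\sup_{t\le T_n}\big|X^2_t/r(n)-w^n((X^1_t)_+/n)\big|\to0
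\quad\text{in $P_0$-probability, as }n\to\infty.
\]
This property is unaffected by rescaling the coordinates. In adapted coordinates,
\eqref{lln} and \eqref{clt} imply $(G)$: take $r(n)$ a multiple of $\sqrt n$ and
$w^n(s)=X^2_{sn/v_1}/r(n)$. By Lemma \ref{ren}(i), under transience $(G)$ holds for
$P_0$ if and only if it holds for $P^+$.

\begin{thm}\label{gauss}
$(d\ge2)$ If $X^1_t\to\infty$ $P_0$-a.s.\ and $(G)$ holds, then \eqref{M} holds.
\end{thm}

\subsection{Two diffusions in one environment}

Write $Y_m=X^2_{T_m}$. Let $\mathbf P$ be the annealed law of two diffusions
$X,X'$ run independently from $0$ in the same environment, and let
$Z_m=|Y_m-Y'_m|$. The next lemma shows that the quenched law spreads on the same
scale as the annealed one.

\begin{lemma}\label{two}
There is $\delta>0$ such that for every large integer $n$, some integer
$B\in[n,2n]$ satisfies $\mathbf P[Z_B\ge\delta r(B)]\ge\frac12$.
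\end{lemma}

\begin{proof}
Let $K$ be a large integer, $h_i=K^i$ and $r_i=r(h_i)$. Then
$r_{i+1}/r_i\to\sqrt K$. We claim that there is $i_0$ with the following property.
For $i\ge i_0$, given the pasts of both diffusions at a level $m$ with $Z_m>r_i$,
the event
\begin{equation}\label{step}
Z_{m'}>r_i/2\ \text{ for }m<m'\le m+h_{i+1},\qquad Z_{m+h_{i+1}}>r_{i+1}
\end{equation}
has probability at least $K^{-3/4}$.

Require that both diffusions mark level $m$, and then stay above $m+\frac14$ until
level $m+h_{i+1}$. This part of the environment is independent of the pasts.
Consider first independent environments. A Brownian motion of variance $2$ started
at $K^{-1/2}$ stays above $\frac23K^{-1/2}$ up to time $1$, and ends above $2$,
with probability at least $cK^{-1/2}$. So, by $(G)$ for $P^+$ and for large $i$,
with probability at least $c(\kappa p)^2K^{-1/2}$ the event \eqref{step} occurs and
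the two paths after the kicks visit no adjacent cubes. By \eqref{fact} this bound
holds in the common environment. The claim follows for $K$ large.

Let $E_{m,i}=\{r_{i-1}<Z_m\le r_i\}$ for $i>i_0$, and
$E_{m,i_0}=\{Z_m\le r_{i_0}\}$. Let $h_i\le 2n$ and $m\le2n$. On $E_{m,i}$, apply
\eqref{step} with the indices $i-1,i,i+1,\dots$ until level $2n$ is passed. If
$i=i_0$, replace the first step by the event $Z_{m+1}>r_{i_0}$, whose conditional
probability is bounded below by the support theorem. There are at most
$\log_K(n/h_i)+C$ steps. Hence, with conditional probability at least
$c(h_i/n)^{3/4}$,
\[
Z_{m'}>r_i\quad\text{for all }m'\in[m+2h_{i+1},2n].
\]
At most $2h_{i+1}$ integers $m\le 2n$ can satisfy both this and $Z_m\le r_i$. Thus
\[
\sum_{m\le2n}\mathbf P[E_{m,i}]\le Ch_i(n/h_i)^{3/4}=Cn(h_i/n)^{1/4}.
\]
For a small fixed $\gamma$, the sum of these bounds over all $i$ with
$h_i\le\gamma n$ is at most $n/2$. Let $i$ be the largest such index. Then some
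$B\in[n,2n]$ satisfies $\mathbf P[Z_B\le r_i]\le\frac12$, and
$r_i\ge\delta r(B)$ by regular variation.
\end{proof}

\subsection{Steering through tubes}

Let $\pi(n,\theta,w)$ be the $P_{0,\om}$-probability to reach level $n$ inside the
tube
\[
\{x_1>-1,\ |x_2-\theta x_1|<w\}.
\]
The tube \emph{at $x$} is the translate of this set by $x$.

\begin{lemma}\label{steer}
There are $\Theta,c_0>0$ such that for all large $n$ and all
$|\theta|\le\Theta r(n)/n$,
\[
\mP\big[\pi(n,\theta,\Theta r(n)/16)<c_0\big]\le\tfrac1{32}.
\]
\end{lemma}

\begin{proof}
We take integers $N$ large, then $M$ large, then $n$ large. Choose
$B\in[n/N,3n/N]$ as in Lemma \ref{two}. Put $\rho=r(B)$, so that
$\frac12\le\rho\sqrt N/r(n)\le2$.

A \emph{round} from $x$ consists of two independent runs of the diffusion from $x$
up to level $x_1+B$. It is \emph{good} if both runs stay in the box
\[
x+\{-M<z_1\le B,\ |z_2|<N^{3/4}\rho\}.
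\]
By $(G)$ and transience, a round is good with annealed probability at least
$1-N^{-2}$. After a good round we select the endpoint with the larger second
coordinate with probability $\lambda$, and the other endpoint otherwise. Let $\zeta$
be the selected displacement in the second coordinate, with $\zeta=0$ if the round
is not good. Then
\[
\mathbf E[\zeta]=\mathbf E[Y_B;\text{good}]
+(\lambda-\tfrac12)\,\mathbf E[Z_B;\text{good}].
\]
The last expectation is at least $\delta\rho/3$. By $(G)$, the variable
$Y_B1\{|Y_B|\le N^{3/4}\rho\}$ has mean $o(\rho)$ and second moment at most
$(1+o(1))\rho^2$. So $\mathbf E[\zeta^2]\le3\rho^2$, and by Cauchy--Schwarz
$|\mathbf E[Y_B;\text{good}]|\le o(\rho)+2\rho/N\le\delta\rho/24$. By the choice
of $\lambda$ we can thus give $\mathbf E[\zeta]$ any value in
$[-\delta\rho/8,\delta\rho/8]$.

Put $\Theta=\delta\sqrt N/64$. Then $\theta(B+M+1)$ lies in this interval, and we
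take it as the value of $\mathbf E[\zeta]$. Perform $N$ rounds, starting the first
from $(M+1)e_1$, and each later one from the previously selected point plus
$(M+1)e_1$. The boxes lie in layers at distance $1$, so the rounds are i.i.d.\ under
the annealed law. By Kolmogorov's inequality, with probability at least
$1-N^{-1}-3N^{-1/2}\ge\frac{63}{64}$, all rounds are good and all partial sums of
the $\zeta$'s are within $N^{3/4}\rho$ of their means. In that case we pass level
$n$, and the boxes and the shifts between them lie in the tube of half-width
$3N^{3/4}\rho$. This is less than $\Theta r(n)/32$ when $N$ is large.

The quenched probability of this event is at least $\frac12$, except with
$\mP$-probability $\frac1{32}$. The law of a selected point is at most twice the
law of the endpoint of one run confined to its box. Shifting between the rounds
now gives the claim with $c_0=\frac12(\kappa^{M+2}/2)^{N+1}$.
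\end{proof}

The point of the next lemma is that $s$ does not depend on $\gamma$.

\begin{lemma}\label{tube}
There is $s>0$ such that for every $\gamma\ge1$,
\[
\limsup_{n\to\infty}\ \sup_{|\theta|\le\gamma r(n)/n}\
\mE\big[\pi(n,\theta,r(n)/\gamma)^{-s}\big]<\infty.
\]
\end{lemma}

\begin{proof}
Put $w=r(n)/\gamma$ and $u_j=\Theta r(2^j)/2$. Fix $j_0\ge3$ such that for all
$j\ge j_0$, Lemma \ref{steer} applies at height $2^j$, $u_j\ge2$, and
$1.4\le u_{j+1}/u_j\le1.5$. Let $J$ be the largest $j$ with $4u_j\le w$ and
$u_j/2^j\ge\gamma r(n)/n$. By regular variation there is an integer
$N_0=N_0(\gamma)$ with $N_02^J\ge n$ for large $n$.

The \emph{margin} of a point $x$ is $w-|x_2-\theta x_1|$. Let $j_0\le j\le J$ and
let $x$ have margin at least $u_j$. Its \emph{$j$-tube} is the tube at $x$ of
half-width $u_j/8$ and slope $\theta\pm u_j/2^j$, cut off at height $x_1+2^j$. The
sign is chosen so that it heads towards the axis of the large tube. All points of
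the $j$-tube have margin at least $\frac34u_j$, and those on its top have margin at
least $\frac{15}8u_j\ge u_{j+1}$. Lemma \ref{steer} applies to it.

We define a sequence of states $(m,j,\mu)$. Here $\mu$ is a probability measure on
level $m$, carried by points of margin at least $u_j$. The state is determined by
the environment below level $m-2$. The first state is $(0,J,\delta_0)$. In a given
state, let $W_h$ be the quenched probability, starting from $\mu$, to climb by $h$
inside the $j$-tube of the starting point. Thus $W_0=1$.

\emph{Success:} $W_{2^j}\ge c_0/2$. We keep the normalised exit measure on level
$m+2^j$, and shift it parallel to the axis to level $m+2^j+2$. We replace $j$ by
$\min(j+1,J)$.

\emph{Failure:} otherwise, let $h$ be the first integer with $W_h<c_0/2$. We keep
the normalised exit measure on level $m+h-1$, and shift it parallel to the axis to
level $m+h+2$. We replace $j$ by $j-1$, which is allowed since
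\mbox{$\frac34u_j\ge u_{j-1}$}. If $j=j_0$, we keep $j=j_0$ and restore the margin
by a further bounded shift.

A step from level $m$ uses only coefficients above height $m-1$. By Lemma
\ref{steer} and Markov's inequality, it fails with conditional probability at most
$\frac1{16}$. Let $u(x)$ be the quenched probability to enter $\{x_1\ge n\}$ inside
the large tube. If a step leads from $\mu$ to $\mu'$, then
$\int u\,d\mu\ge c_2\int u\,d\mu'$, where $c_2\in(0,1)$ does not depend on $\gamma$.

Suppose that $F$ of the first $k$ steps fail. Then at most $F$ successes occur
with $j<J$, so at least $k-2F$ occur with $j=J$. If $k-2F\ge N_0$, level $n$ has
been passed, and $\pi\ge c_2^k$. Therefore
\[
\mP[\pi<c_2^k]\le\mP[F>(k-N_0)/2]\le2^k\,16^{-(k-N_0)/2}=4^{N_0}2^{-k}.
\]
It suffices to choose $s$ with $c_2^{-s}=\sqrt2$.
\end{proof}

\subsection{The proof of Theorem \ref{gauss}}

Let $n$ be a large power of $2$, and $F_n=q_n/q_{2n}\ge1$. For a level $m$, let
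$\mu_m$ be the $P_{0,\om}$-law of $X_{T_m}$ given $T_m<T_{-1}$.

\medskip\noindent\emph{Step 1: for every $A$, and for large $n$,
$\mE[F_n^A\,|\,\cG_{n/2}]\le C(A)$.}
Fix an integer $k$. Put $w=r(n)$, $n'=\lfloor n/(4k)\rfloor$, and
$m_i=n/2+(i-1)(n'+2)$ for $1\le i\le k+1$. Thus $m_{k+1}\le n$. For $1\le l\le k$
let $\mathcal S_l=6w(l+k\Z)$.

Fix $i,l\le k$. Shift $\mu_{m_i}$ by $2e_1$. From each point, follow the tube of
half-width $w$ whose axis meets level $m_{i+1}$ at the nearest second coordinate in
$\mathcal S_l$. Let $e_{i,l}$ be the quenched probability to reach level $m_{i+1}$
in this way. Shift the normalised exit measure by $2e_1$. Let $f_{i,l}$ be the
quenched probability to go from there to level $2n$ inside the tube of slope $0$ and
half-width $w$ at the starting point. Since $q_{m_i}\ge q_n$, we have
\begin{equation}\label{route}
q_{2n}\ge\kappa^6q_n\,e_{i,l}f_{i,l}\quad\text{for all }i,l.
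\end{equation}

By Jensen's inequality and Lemma \ref{tube},
$\mE[e_{i,l}^{-s}\,|\,\cG_{m_i}]\le C(k)$. Also $e_{i,l}$ is
$\cG_{m_{i+1}}$-measurable. The tubes that define $f_{i,l}$ lie in
$\{d(x_2,\mathcal S_l)<2w\}$, and for different $l$ these sets are at distance at
least $2w$. Hence, in the same way,
$\mE[\prod_lf_{i,l}^{-s}\,|\,\cG_{m_{i+1}}]\le C(k)$.

By \eqref{route}, if $F_n>\kappa^{-6}e^{2t}$, then either $\min_le_{i,l}<e^{-t}$ for
every $i$, or $\max_lf_{i,l}<e^{-t}$ for some $i$. Given $\cG_{n/2}$, each of these
events has probability at most $C(k)e^{-kst}$. Since $k$ is arbitrary and $s$ is
fixed, Step 1 follows.

\medskip\noindent\emph{Step 2: $F_n\to1$ in conditional probability given
$\cG_{n/2}$, uniformly.}
A path with $T_n<T_{-1}<T_{2n}$ has no cut in $[n/2,n-1]$. So by Lemma
\ref{ren}(ii),
\[
\mE\big[(q_n-q_{2n})/q_{n/2}\,\big|\,\cG_{n/2}\big]\le\eps(n/2-1).
\]
Moreover $q_{2n}/q_{n/2}\ge\kappa^3\int q(x+2e_1)\mu_{n/2}(dx)$. Given $\cG_{n/2}$,
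the integral is smaller than $\eta$ with probability at most $2\mP[q<2\eta]$. This
tends to $0$ with $\eta$, and Step 2 follows.

\medskip
The two steps show that for each $A$ there are constants $\eps_j\to0$ such that
\[
\mE[F_{2^j}^{2A}\,|\,\cG_{2^{j-1}}]\le1+\eps_j,\qquad j\ge1.
\]
The variable $F_{2^{j-2}}$ is $\cG_{2^{j-1}}$-measurable. Applying Cauchy--Schwarz
to separate even and odd $j$, we get $\mE[q_{2^J}^{-A}]\le e^{o(J)}$. As $q_n$ is
monotone, this gives \eqref{M}. \qed

\section{Condition $(T)$ for transient diffusions in the plane}\label{s:plane}

\begin{thm}\label{plane}
$(d=2)$ If $X_t\cdot\ell\to\infty$ $P_0$-a.s., then there is an asymptotic direction
$v$ with $v\cdot\ell>0$, and $(G)$ holds in adapted coordinates.
\end{thm}

Put $\Lambda(h,\theta)=\sup_{t\le T_h}|X^2_t-\theta X^1_t|$. Call $(h,\theta,u)$
\emph{admissible} if
\[
h\ge3,\qquad u\ge1+|\theta|,\qquad P^+[\Lambda(h,\theta)\le u]\ge\tfrac34.
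\]
For given $h\ge3$ and $\theta$ this holds when $u$ is large. Constants below do not
depend on the triple.

\begin{lemma}\label{barrier}
If $(h,\theta,u)$ is admissible, then $P^+[\Lambda(h-1,\theta)>mu]\le Ce^{-cm}$ for
all $m>0$.
\end{lemma}

\begin{proof}
For $k\ge1$ consider the parallelogram
\[
\Pi_k=\{-\tfrac34<x_1<h-1,\ |x_2-\theta x_1-6ku|<2u\}.
\]
Let $g(z)$ be the quenched probability, from $z$, to leave $\Pi_k$ through its top.
Translate the event $\{\Lambda(h,\theta)\le u\}$ by $(-1,6ku-\theta)$. This shows
that the average of $g$ over a translate of $Q$, lying below level $0$, has mean at
least $\frac34p$. So with probability at least $p/2$ there is $z\in\Pi_k$ with
$z_1<0$ and $g(z)\ge p/4$. Call $\Pi_k$ \emph{good} in that case.

Started from such a $z$, the process $g(X_t)$ is a continuous martingale that ends
at $0$ or $1$. With positive probability it stays above $p/8$. Hence a curve in
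$\Pi_k$ joins $z$ to the top, along which $g\ge p/8$. A path that crosses $\Pi_k$
sideways, at heights in $(\frac14,h-1)$, must hit this curve. From there it reaches
level $h-1$ before completing the crossing with probability at least $p/8$.

The sets $\Pi_k$ are at mutual distance at least $2$, so they are good
independently. Starting in $Q$, the annealed probability to cross
$\Pi_1,\dots,\Pi_k$ at heights in $(\frac14,h-1)$ is thus at most $(1-p^2/16)^k$.
The same holds on the other side. It remains to divide by $p$.
\end{proof}

\begin{lemma}\label{slope}
There are $\theta_*\in\R$ and $h_0$ with the following property. If $(h,\theta,u)$
is admissible and $h\ge h_0$, then $(h',\theta_*,Cu(h'/h)^{2/3})$ is admissible for
all $h'\ge h$.
\end{lemma}

\begin{proof}
Let $K$ be a large integer, and let $h$ be large given $K$. Split a $P^+$-path into
i.i.d.\ blocks, each ending at the first cut at least $h/2$ above its base. A block
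is \emph{regular} if its height is at most $h/2+\sqrt h$. By Lemma \ref{ren}(ii),
this has probability tending to $1$ as $h\to\infty$.

For a regular block, let $\zeta$ be the increment of $x_2-\theta x_1$ between its
base and its end, and let $\Lambda^*$ be the largest absolute increment from its
base. Set both to $0$ for other blocks. By Lemma \ref{barrier},
$E^+[\zeta^2]\le E^+[(\Lambda^*)^2]\le Cu^2$. Put
$\theta'=\theta+2E^+[\zeta]/h$, so that $|\theta'-\theta|\le Cu/h$.

The first $2K$ blocks reach level $Kh$. If all are regular, then at any point of
block $j+1$ we have $x_1=jh/2+O(h)$, and therefore
\[
x_2-\theta'x_1=\sum_{i\le j}(\zeta_i-E^+[\zeta])+O(\Lambda^*_{j+1}+u).
\]
By the inequalities of Kolmogorov and Chebyshev,
$\Lambda(Kh,\theta')\le C\sqrt K\,u$ with probability at least $\frac34$, where $C$
does not depend on $K$. Fix $K$ so that $C\sqrt K\le K^{2/3}$. Then
$(Kh,\theta',K^{2/3}u)$ is admissible.

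Iterating gives admissible triples $(K^kh,\theta_k,K^{2k/3}u)$. The slopes converge
to some $\theta_*$, with $|\theta_k-\theta_*|\le CK^{-k/3}u/h$. This gives the stated
bound. The limit does not depend on the initial triple. Indeed, two events of
probability at least $\frac34$ intersect, so two such limits differ by
$O(h'^{-1/3})$ for every large $h'$.
\end{proof}

Put $y=x_2-\theta_*x_1$. For a piece, let $\xi$ be the value of $y$ at its end, and
let $\lambda\ge|\xi|$ be the supremum of $|y|$ over it. Since $E^+[H]<\infty$,
\[
\eps_*(h)=\sup_{h'\ge h}h'P^+[H>h']\longrightarrow0.
\]

\begin{lemma}\label{wide}
If $(h,\theta_*,u)$ is admissible, and $h$ and $m$ exceed some constant, then
\[
E^+[\lambda;\lambda>mu]\le C\,\frac uh\,\big(e^{-cm}+m\,\eps_*(h)\big).
\]
\end{lemma}

\begin{proof}
Call a piece \emph{wide} if $\lambda>mu$ and $H\le h/4$, and let $\sigma$ be the
probability of this. If a piece is wide and the earlier pieces have total height at
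most $h/4$, then $\Lambda(h-1,\theta_*)>mu/2$. For large $m$, Lemma \ref{barrier}
applied to the first piece gives $\sigma\le\frac12$.

Let $k=\lfloor h/(16E^+[H])\rfloor$. Given that the first wide piece has index at
most $k$, the earlier pieces have mean height at most $2E^+[H]$ each. So their total
height is at most $h/4$ with probability at least $\frac12$. Hence
$1-(1-\sigma)^k\le Ce^{-cm}$, and for large $m$,
\[
P^+[\lambda>mu,\ H\le h/4]\le Ce^{-cm}/h.
\]
Apply this to the triples $(2^{j+2}h,\theta_*,u_j)$, $j\ge0$, which are admissible
for $u_j=C2^{2j/3}u$ by Lemma \ref{slope}. Integrating in $m$, we get
\[
E^+[\lambda;\lambda>mu_j,\ H\le2^jh]\le Ce^{-cm}u_j/(2^jh).
\]
Splitting according to the dyadic size of $H/h$ now gives
\[
E^+[\lambda;\lambda>mu_0]\le\sum_{j\ge0}Ce^{-cm}\frac{u_j}{2^jh}
+\sum_{j\ge1}mu_j\,P^+[H>2^{j-1}h].
\]
Both series are dominated by geometric ones. Replacing $m$ by $mu/u_0$ gives the
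claim.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{plane}}]
By Lemma \ref{wide}, $E^+[\lambda]<\infty$. The law of large numbers for the pieces
gives $y(X_t)/X^1_t\to E^+[\xi]/E^+[H]$ a.s. Lemma \ref{slope} forces $E^+[\xi]=0$.
So $(1,\theta_*)$ is an asymptotic direction, and $y$ is a multiple of the second
adapted coordinate.

Set $V(u)=E^+[\xi^2;\lambda\le u]$ and $S(u)=uE^+[\lambda;\lambda>u]$. The function
$V$ is non-decreasing, and positive for large $u$ by Lemma \ref{ren}(iii). Both $V$
and $S$ are $o(u^2)$. For a small fixed $\eta$, let
\[
h=\lfloor\eta u^2/(V(u)+S(u))\rfloor,
\]
which tends to infinity with $u$. The first $h$ pieces reach level $h$. All of them
have $\lambda\le u$, except with probability at most $\eta$. The sum of their
variables $\xi1\{\lambda\le u\}$ has mean at most $\eta u$ in absolute value, and
variance at most $\eta u^2$. By Kolmogorov's inequality, $(h,\theta_*,4u)$ is
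admissible for large $u$.

Let $\eps\in(0,1)$. Lemma \ref{wide} now shows that for a suitable $m>1$ and all
large $u$,
\[
S(mu)\le\eps\,(V(u)+S(u)),\quad\text{and so}\quad
\frac{S(mu)}{V(mu)}\le\eps\Big(1+\frac{S(u)}{V(u)}\Big).
\]
Iterating, we find $\limsup S/V\le\eps/(1-\eps)$. Hence $S=o(V)$, and in particular
\begin{equation}\label{normal}
u^2P^+[\lambda>u]=o\big(E^+[\xi^2;|\xi|\le u]\big).
\end{equation}

Since $|\xi|\le\lambda$, this places $\xi$ in the domain of attraction of the normal
law \cite[XVII.5]{Fe}. The norming function $\tilde r$ is regularly varying with
index $\frac12$, and $kE^+[\xi^2;|\xi|\le\tilde r(k)]\sim\tilde r(k)^2$. The partial
sums of the $\xi$'s, so normed, converge to Brownian motion \cite{Sk}. By
\eqref{normal}, the largest $\lambda$ among the first $k$ pieces is $o(\tilde r(k))$
in probability. The heights obey the law of large numbers. Hence $(G)$ holds for the
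coordinate $y$, with $r(n)=\tilde r(n/E^+[H])$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
In all three cases there is an asymptotic direction $v$ with $v\cdot\ell>0$. In case
(a) this is part of Theorem \ref{plane}. Let $\ell'$ be any unit vector with
$v\cdot\ell'>0$. The hypothesis then holds with $\ell'$ in place of $\ell$.

In coordinates adapted to $\ell'$, we obtain \eqref{M} from Theorems \ref{plane} and
\ref{gauss} in case (a), from Theorem \ref{high} in case (b), and from Theorem
\ref{gauss} in case (c). Theorem \ref{crit} gives \eqref{T} for $\ell'$ and all
$\gamma>0$. These vectors $\ell'$ form a neighborhood of $\ell$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{ren}]
Transience gives $P_0[T_{-M}=\infty]\to1$ as $M\to\infty$. Shifting upwards by $M$
shows that $p>0$ and that $q>0$ a.s.

The quenched law of the path up to $T_n$, with the marks below $n$, is
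$\cG_n$-measurable. The mark at $n$ and the displacement of the kick have a law that
does not depend on $\om$. After the kick, the path killed at height $n+\frac14$,
together with its marks, uses only the coefficients in $\{x_1>n+\frac14\}$. The first
two assertions of (i) follow from \eqref{range} and stationarity.

For (ii), say that level $n$ \emph{passes} if it is marked and the path stays above
$n+\frac14$ from the end of the kick until $T_{n+h'}$. This is decided by the past at
level $n+h'$. Given the past at level $n$, it has probability at least $\kappa p$.
The conditional probability that $n$ passes without being a cut is at most a
deterministic $\eps'(h')$, which tends to $0$ by transience. Test the levels
$n,n+h',\dots,n+(k-1)h'$. If $kh'\le h$, the probability in (ii) is at most
$(1-\kappa p)^k+k\eps'(h')$. Choose first $k$ and then $h'$ large.

By (ii) there are infinitely many cuts. On the event that $n$ is a cut, the past at
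level $n$ decides which lower levels are cuts. For $n\ge1$ it also decides whether the
path ever drops to height $\frac14$. We may thus apply the first part of (i) at each
possible value of the $i$-th cut. This shows that the path after that cut has law
$P^+$ and is independent of what precedes, which completes (i) and shows that the
pieces are i.i.d.

Under $P_0$ each level is a cut with probability $\kappa p$. On the other hand, by the
law of large numbers the cuts have asymptotic density $1/E^+[H]$. So
$E^+[H]=1/(\kappa p)$. This argument is due to Zerner in the discrete setting; see
\cite[Lemma 3.2.5]{Ze}. The statement about $\chi$ follows from stationarity in the
transverse directions. This proves (iii).

Under \eqref{lln}, the first $k$ pieces are a.s.\ completed by time $Ck$ when $k$ is
large. Let $D_j$ be the diameter of the path on $[j,j+1]$. By Bernstein's inequality,
$D_j$ has Gaussian tails given the earlier path, uniformly in $\om$. Hence a.s.
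\[
\limsup_{k\to\infty}\ k^{-1}\sum_{j\le Ck}(1+D_j)^d<\infty.
\]
A unit time interval meets at most two pieces. So the i.i.d.\ volumes in (iv) have
a.s.\ bounded averages, and their mean is finite.
\end{proof}

\end{document}
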